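\documentclass[a4paper,11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{assumption}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{eg}[thm]{Example}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbf{E}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\aA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\gG}{\mathcal{G}}
\newcommand{\lL}{\mathcal{L}}
\newcommand{\rR}{\mathcal{R}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\la}{\lessapprox}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\dv}{div}
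\DeclareMathOperator{\osc}{osc}

\title{Weak universality of $\Phi^4_3$: non-linear smoothing mechanism\\ and convergence of the Gibbs measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study a three dimensional lattice field driven by white noise. Neighbouring values interact through a uniformly convex potential, and each value feels a weak symmetric on-site potential. The interaction carries no small parameter, so the smoothing mechanism remains non-linear at the microscopic scale. We prove that, for a suitable mass, the rescaled field converges to the dynamical $\Phi^4_3$ model. The limiting diffusivity is a homogenised coefficient. The coupling constant is an average of the fourth derivative of the on-site potential against the one-site law of the Ginzburg--Landau $\nabla\phi$ model. If this fourth derivative is uniformly positive, we also prove that the Gibbs measures converge to the $\Phi^4_3$ measure.
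\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Statement of the main results}

For $\bar a,\lambda>0$, the dynamical $\Phi^4_3$ model on $\T^3=(\R/\Z)^3$ is the singular stochastic PDE
\begin{equation}\label{eq:phi43}
\partial_t\Phi=\bar a\Delta\Phi-\lambda\Phi^3+(m+\infty)\Phi+\xi ,
\end{equation}
driven by space-time white noise. The symbol $\infty$ stands for a counterterm which diverges when a regularisation is removed. Once a convention for it is fixed (see Appendix~\ref{app:standard}), the solutions are labelled by $m\in\R$. They were constructed by Hairer \cite{Hai14}, and by other methods in \cite{CC18,Kup16}. They are global in time \cite{MW17}, and their invariant measure is the $\Phi^4_3$ measure of Euclidean field theory.

One expects \eqref{eq:phi43} to describe any three dimensional system near its critical point which has local noise, a local smoothing mechanism and a weak symmetric potential. Hairer and Xu \cite{HX18} proved a statement of this type in which the smoothing is the Laplacian. Erhard and Xu \cite{EX22} asked what happens when the smoothing mechanism is changed. They treated a large class of Fourier multipliers, and found that the whole multiplier enters the value of $\lambda$. These smoothing mechanisms are linear, so the microscopic system is a small perturbation of an explicit Gaussian one.

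In this article we remove the linearity. Let $N$ be odd, $\eps=1/N$ and $\T_\eps=(\eps\Z/\Z)^3$. From now on $\xi(t,x)=\eps^{-3/2}\dot B_x(t)$ is the lattice white noise, where the $B_x$ are independent Brownian motions. We consider
\begin{equation}\label{eq:main}
\partial_t\Phi_\eps=\aA_\eps(\Phi_\eps)-\eps^{-\frac32}V'(\sqrt\eps\,\Phi_\eps)+C_\eps\Phi_\eps+\xi\qquad\text{on }\R^+\times\T_\eps ,
\end{equation}
with the smoothing mechanism
\begin{equation*}
\aA_\eps(\Phi)(x)=\eps^{-\frac52}\sum_{y\sim x}W'\big(\sqrt\eps\,(\Phi(y)-\Phi(x))\big).
\end{equation*}
The sum is over nearest neighbours. The argument of $W'$ is typically of order one, so $\aA_\eps$ does not linearise as $\eps\to0$.

\begin{assumption}\label{as:main}
The functions $W,V:\R\to\R$ are even, and satisfy the following.
\begin{enumerate}
\item $W\in C^3$, $W'''$ is bounded, and $a_-\le W''\le a_+$ for some $0<a_-\le a_+<\infty$.
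\item $V\in C^5$, and $V^{(5)}$ has at most polynomial growth.
\end{enumerate}
\end{assumption}

There is no restriction on $a_+/a_-$. Let $H_\eps(\Phi)=\sum W(\sqrt\eps(\Phi(y)-\Phi(x)))$, summed over the edges $\{x,y\}$ of $\T_\eps$. The role of the free field is played by the probability measure
\begin{equation*}
\gamma_\eps(\mathrm d\Phi)\propto\exp\Big(-2H_\eps(\Phi)-\eps^3\sum_x\Phi(x)^2\Big)\dd\Phi .
\end{equation*}
We show in Proposition~\ref{pr:constants} that the law of $\sqrt\eps\,\Phi(0)$ under $\gamma_\eps$ converges to a probability measure $\nu$ with finite moments. The same proposition defines a homogenised diffusivity $\bar a\in[a_-,a_+]$. Both depend on $W$ only. We set
\begin{equation}\label{eq:lambda}
\lambda=\frac16\int_\R V^{(4)}\dd\nu .
\end{equation}
Lattice functions are extended to $\T^3$ as piecewise constant functions. We fix $\alpha_0\in(\frac12,\frac23)$, and write $\cC^{-\alpha_0}$ for the closure of the smooth functions in the H\"older--Besov space of that regularity.

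\begin{thm}\label{th:dynamics}
Let Assumption~\ref{as:main} hold and suppose $\lambda>0$. There are constants $C^0_\eps$, with $\eps C_\eps^0\to\int V''\dd\nu$, for which the following is true. Let $m\in\R$, $T>0$, $u_0\in C^\infty(\T^3)$ and $C_\eps=C_\eps^0+m$. Let $\Phi_\eps$ solve \eqref{eq:main}, where $\Phi_\eps(0)-u_0$ has law $\gamma_\eps$ and is independent of the noise.

Then the probability that $\Phi_\eps$ explodes by time $T$ tends to zero, and $\Phi_\eps$ converges in law in $C([0,T],\cC^{-\alpha_0})$ to the solution of \eqref{eq:phi43}. The initial condition of the limit is $u_0$ plus an independent centred Gaussian field with covariance $\frac12(1-\bar a\Delta)^{-1}$.
\end{thm}

\begin{thm}\label{th:measure}
Let Assumption~\ref{as:main} hold and suppose $\inf V^{(4)}>0$. For every $m\in\R$, with the same constants $C_\eps=C_\eps^0+m$, the Gibbs measures
\begin{equation*}
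\pi_\eps(\mathrm d\Phi)\propto\exp\Big(-2H_\eps(\Phi)-2\eps\sum_xV(\sqrt\eps\,\Phi(x))+C_\eps\eps^3\sum_x\Phi(x)^2\Big)\dd\Phi
\end{equation*}
converge weakly on $\cC^{-\alpha_0}$ to the $\Phi^4_3$ measure with parameters $(\bar a,\lambda,m)$.
\end{thm}

\begin{proof}[Proof of Theorems~\ref{th:dynamics} and~\ref{th:measure}]
Both follow from Corollary~\ref{co:coupling}. In the second case, let $\Phi_\eps$ denote a sample of $\pi_\eps$. The corollary provides fields $\bar\Phi^-_\eps\le\bar\Phi^+_\eps$, each converging in law to the claimed limit, a field $\Xi_\eps$ tending to zero in probability, and numbers $\delta\to0$, such that
\begin{equation}\label{eq:sandwich}
\bar\Phi_\eps^--\delta\le\Phi_\eps-\Xi_\eps\le\bar\Phi_\eps^++\delta
\end{equation}
with probability tending to one. The pair $(\bar\Phi_\eps^-,\bar\Phi_\eps^+)$ is tight. The components of any limit point are ordered and have the same law, so they are equal. Hence $\bar\Phi_\eps^+-\bar\Phi_\eps^-\to0$ in probability.

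The norm of $\cC^{-\alpha_0}$ is equivalent to $\sup_{r\le1}r^{\alpha_0}\|e^{r^2\Delta}\cdot\|_{L^\infty}$, which is monotone on non-negative functions. By \eqref{eq:sandwich}, it follows that $\Phi_\eps-\Xi_\eps-\bar\Phi_\eps^-+\delta\to0$ in probability.
\end{proof}

\begin{rmk}
If $W$ is quadratic, then $\bar a=W''$, the measure $\nu$ is Gaussian, and \eqref{eq:lambda} is the lattice version of the formula in \cite{EX22}. For general $W$, both the diffusivity and the averaging measure are determined by the interacting microscopic system.
\end{rmk}

\begin{eg}
Let $W(p)=\frac12p^2+b\log\cosh p$, with $b\ge0$ arbitrarily large. For $V(y)=y^4/4$ both theorems apply, and $\lambda=1$. For $V(y)=y^6/6$, Theorem~\ref{th:dynamics} applies with $\lambda=10\int y^2\,\nu(\mathrm dy)$.
\end{eg}

\begin{rmk}
We point out the limits of the statements.
\begin{enumerate}
\item The lattice makes \eqref{eq:main} meaningful with white noise. Uniform convexity of $W$ gives a comparison principle and Nash's estimates, and we need both. In particular, the higher order operators of \cite{EX22} are not special cases of $\aA_\eps$.
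\item Theorem~\ref{th:dynamics} puts no sign condition on $V$ other than $\lambda>0$. Theorem~\ref{th:measure} needs some global condition, if only for $\pi_\eps$ to exist. We do not claim that ours is optimal.
\item The constant $C_\eps$ is given by the expectations in \eqref{eq:C}. We determine its asymptotics to leading order only.
\end{enumerate}
\end{rmk}

\subsection{Motivation and related works}

\subsubsection{Weak universality and homogenisation}

The study of weak universality for general non-linearities by pathwise methods began with the work of Hairer and Quastel \cite{HQ18} on the KPZ equation. For $\Phi^4_3$, the result of \cite{HX18} was extended to non-Gaussian noise \cite{SX18}, non-polynomial potentials \cite{FG19} and the whole space \cite{ZZ23}. Duch \cite{Duc21} treated a wide class of semilinear equations in the full subcritical regime. Stronger quintic terms and long-range noise were considered recently in \cite{CK26} and \cite{GT26}. The Glauber dynamics of the Kac--Ising model was shown to converge to \eqref{eq:phi43} in \cite{GMW25}. In all these works, the smoothing operator is linear to leading order. For the KPZ equation, non-linear smoothing has been handled with the help of the product invariant measures available in one dimension \cite{DGP17,Yan25}.

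Without the potential $V$, equation \eqref{eq:main} is the Ginzburg--Landau $\nabla\phi$ model. Its hydrodynamic limit is due to Funaki and Spohn \cite{FS97}. Its Gaussian fluctuations are due to Naddaf and Spencer \cite{NS97} and to Giacomin, Olla and Spohn \cite{GOS01}. Quantitative versions were developed in \cite{AW22,AD24}, and Deuschel and Rodriguez \cite{DR24} identified the scaling limit of the square of the field in three dimensions. Homogenisation of singular SPDEs with deterministic periodic coefficients was studied in \cite{CX23,HSi25}. Here the coefficients are random and are produced by the noise that drives the equation. To our knowledge, Theorems~\ref{th:dynamics} and~\ref{th:measure} are the first derivations of $\Phi^4_3$ from a system whose smoothing mechanism stays non-linear.

Several ideas in the proof come from earlier work. Poincar\'e inequalities in probability were used for correctors in \cite{GO11}, and for the stochastic objects of singular SPDEs in \cite{LOTT24,HSt24}; see also \cite{FG19}. Our gradient bound for the heat kernel combines an annealed estimate in the style of Delmotte and Deuschel \cite{DD05} with concentration, as in Marahrens and Otto \cite{MO15}, and with an iteration of Avellaneda--Lin type \cite{AL87}. The construction of supersolutions is a version of Evans' perturbed test function method \cite{Eva89}. Splitting the force into scales is in the spirit of \cite{Kup16,Duc21}, and the maximum principle was used for a priori bounds on $\Phi^4_3$ in \cite{MoW20}.

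\subsubsection{The microscopic model}

On $(\Z/N\Z)^3$, consider the interacting diffusions
\begin{equation}\label{eq:micro}
\mathrm d\phi_x=\sum_{y\sim x}W'(\phi_y-\phi_x)\dd s-\eps\big(V'(\phi_x)-\theta\phi_x\big)\dd s+\mathrm dB_x .
\end{equation}
This is an anharmonic crystal in a weak on-site potential. The field $\eps^{-1/2}\phi_{x/\eps}(t/\eps^2)$ solves \eqref{eq:main} with $C_\eps=\theta/\eps$. The averaged potential $y\mapsto(V*\nu)(y)-\theta y^2/2$ has a pitchfork bifurcation at $\theta=\int V''\dd\nu$. Theorem~\ref{th:dynamics} locates, near this value, a window of width $\eps$ in which \eqref{eq:micro} is described by the $\Phi^4_3$ family.

\subsection{Structure of the article}

Section~\ref{sec:setup} explains the strategy, defines the stochastic objects and states the bounds on them (Theorem~\ref{th:objects}). Section~\ref{sec:solution} deduces from these bounds a pathwise comparison between \eqref{eq:main} and the standard lattice $\Phi^4_3$ model. Section~\ref{sec:objects} proves Theorem~\ref{th:objects}, and does not use Section~\ref{sec:solution}. Appendix~\ref{app:heat} contains the functional inequalities and the heat kernel estimates. Appendix~\ref{app:standard} states what we quote about the standard model.

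\subsection{Notations}

Let $\nabla_iy(x)=\eps^{-1}(y(x+\eps e_i)-y(x))$. An \emph{edge field} is a triple $g=(g_1,g_2,g_3)$, where $g_i(x)$ is attached to the edge from $x$ to $x+\eps e_i$. Products of edge fields are taken edge by edge, and $\e_i$ is the indicator of the edges in direction $i$. We write $\dv=-\nabla^*$ and $\Delta=\dv\nabla$. Let $y^\circ$ be the average of $y$ over the two ends of an edge, and let $(g\cdot g')(x)$ be half the sum of $gg'$ over the six edges at $x$. Then
\begin{equation}\label{eq:leibniz}
\nabla(yz)=y^\circ\nabla z+z^\circ\nabla y,\qquad \dv(g\,y^\circ)=y\dv g+g\cdot\nabla y .
\end{equation}
Repeated indices are summed, and $|x|$ is the $\ell^1$ distance to the origin.

The pairing $\langle\cdot,\cdot\rangle$ and the $L^q$ norm $\|\cdot\|_{0,q}$ refer to the measure $\eps^3\sum_x$. Let $S_r=e^{r^2\Delta}$ and $S_r^\perp=1-S_r$. We define
\begin{align*}
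\|y\|_{n,q}&=\textstyle\sum_{j\le n}\|\nabla^jy\|_{0,q},&&n=1,2,3,\\
\|y\|_{\alpha,q}&=\|y\|_{0,q}+\textstyle\sup_{z\neq0}|z|^{-\alpha}\|y(\cdot+z)-y\|_{0,q},&&0<\alpha<1,\\
\|f\|_{-\alpha,q}&=\textstyle\sup_{0\le r\le1}(r+\eps)^\alpha\|S_rf\|_{0,q},&&\alpha>0 .
\end{align*}
We omit $q$ when $q=\infty$. For functions of time, these symbols include a supremum over the time interval under consideration.

We write $A\lesssim B$ for an inequality up to a constant independent of $\eps$. We write
\begin{equation*}
A\la B
\end{equation*}
if $A\le\Lambda B$ for a random variable $\Lambda\ge1$ such that $(\E\Lambda^p)^{1/p}\le C_{p,\kappa}\,\eps^{-\kappa}$ for all $p\ge1$ and $\kappa>0$. The variable $\Lambda$ does not depend on the points, times or arbitrary functions that appear in the inequality. Thus powers of $|\log\eps|$ are $\la1$. \emph{With high probability} means on an event, with the same uniformity, whose probability tends to one. For every $\kappa>0$ we have $\Lambda\le\eps^{-\kappa}$ with high probability. Throughout, $\eps$ is sufficiently small.

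\section{Setting up the proof}\label{sec:setup}

\subsection{Heuristic explanation}

Let $X$ solve the equation without $V$, and write $\Phi_\eps=X+u$. Since $\aA_\eps$ only sees differences, adding a slowly varying function $u$ does not disturb the microscopic statistics of $X$. The cubic term in the Taylor expansion of the force is $\frac16V^{(4)}(\sqrt\eps X)u^3$, and it averages to $\lambda u^3$. The operator acting on $u$ is, to leading order, the linearisation of $\aA_\eps$ around $X$. It has rapidly oscillating random coefficients, and it homogenises to $\bar a\Delta$.

Two things stand in the way of the usual proof. The field $X$ has no explicit chaos expansion. Also, the gradient of $u$ oscillates on the lattice scale, so there is no Schauder estimate above regularity one, whereas the solution theory of $\Phi^4_3$ needs slightly more.

We handle the first point with the Gaussian Poincar\'e inequality. For the second, we note that regularity one is exactly borderline. It gives estimates that lose only $\eps^{-o(1)}$, which is enough for stability over times $\eps^\kappa$. With these we build functions that solve \eqref{eq:main} up to an error that is \emph{pointwise} smaller than a power of $\eps$. A small constant force then turns them into sub- and supersolutions, and the comparison principle carries the information to long times. In the standard model a small constant force is a small Cameron--Martin shift, so it does not affect the limit.

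\subsection{Definition of the stochastic objects}

Let $T_\eps=|\log\eps|^2$. We will only need the noise on $[-T_\eps,T_\eps]$, and we extend it periodically from this interval. This makes space-time compact, with volume $\la1$, and it preserves stationarity. The symbol $L^2$ refers to one period of space-time. Let $X$ be the periodic solution of
\begin{equation}\label{eq:X}
\partial_tX=\aA_\eps(X)-X+\xi .
\end{equation}
It exists and is unique because, by the maximum principle, the flow of \eqref{eq:X} contracts the supremum distance by a factor $e^{-t}$. Set
\begin{equation*}
a=W''(\eps^{\frac32}\nabla X),\qquad\lL=\partial_t-\dv a\nabla+1,
\end{equation*}
and let $\gG$ be the inverse of $\lL$ on periodic functions. The correctors, their fluxes, and the two-scale expansion of a function $\psi$ are
\begin{equation*}
\chi_i=\gG\dv(a\e_i),\qquad J_i=a(\e_i+\nabla\chi_i),\qquad\psi^\chi=\psi+\chi_i\nabla_i\psi .
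\end{equation*}
Next, let
\begin{equation*}
C^{(1)}=\eps^{-1}\E V''(\sqrt\eps X),\qquad F(y)=\eps^{-\frac32}V'(\sqrt\eps y)-C^{(1)}y,\qquad f_j=F^{(j)}(X)\quad(0\le j\le4).
\end{equation*}
The constant in \eqref{eq:main} is
\begin{equation}\label{eq:C}
C_\eps=C^{(1)}-C^{(2)}-1+m_\eps,\qquad C^{(2)}=\E\big[f_1\gG f_1+f_2\gG f_0\big].
\end{equation}
Here $m_\eps=m_\eps^0+m$, and the bounded sequence $m_\eps^0$ is the convention fixed in Theorem~\ref{th:standard}. For the bounds below, only the boundedness of $m_\eps$ matters.

The \emph{standard model} is the special case $W(p)=\bar ap^2/2$, $V(y)=\lambda y^4/4$, with the same noise and the same $m_\eps$. We mark its objects with a bar. Thus $\bar\lL=\partial_t-\bar a\Delta+1$, the field $\bar X$ is Gaussian, and the $\bar f_j$ are multiples of its Wick powers. Everything we prove for \eqref{eq:main} applies to the standard model as well.

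For a scale $\sigma\in[\eps,1]$, we finally define
\begin{gather*}
Y_\sigma=\gG S_\sigma^\perp f_0,\qquad Z_\sigma=\gG S_\sigma^\perp f_1,\qquad\widetilde Y_\sigma=\gG S_\sigma(f_0-\bar f_0),\\
b_0=\E\big[f_1\gG S_\sigma f_1+f_2\gG S_\sigma f_0\big],\qquad b_1=\E[f_1Z_\sigma],\qquad b_2=\E[f_2Y_\sigma].
\end{gather*}
Then $C^{(2)}=b_0+b_1+b_2$. We drop the index $\sigma$ when it is clear from the context.

\begin{thm}\label{th:objects}
There is $c\in(0,\frac12]$ such that the following bounds hold for every deterministic $\sigma\in[\eps,1]$, for $q\in\{2,\infty\}$, and for all functions $\psi,\zeta,y$.

\noindent\emph{(i) Sizes.}
\begin{equation}\label{eq:sizes}
\|X\|_{-\frac12}+\sum_{j=0}^3\|f_j\|_{\frac{j-3}2}+\|\chi\|_1+\eps^{-1}\|\chi\|_0\la1 .
\end{equation}
\emph{(ii) Low frequencies.}
\begin{align}
\|X-\bar X\|_{-1}+\|f_2-\bar f_2\|_{-1}+\|f_3-\bar f_3\|_{-1}+\|f_1\chi\|_{-1}&\la\eps^c,\label{eq:low1}\\
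\|(f_1-\bar f_1)\psi\|_{-2,q}&\la\eps^c\|\psi\|_{2,q},\label{eq:low2}\\
\|\lL\psi^\chi-\bar\lL\psi-\chi_i\nabla_i\partial_t\psi\|_{-1,q}&\la\eps^c\|\psi\|_{3,q},\label{eq:low3}\\
\|\widetilde Y\|_1+|b_0-\bar b_0|&\la\eps^c\sigma^{-4}.\label{eq:low4}
\end{align}
\emph{(iii) High frequencies.}
\begin{gather}
\|Z\|_1+\|Y\|_{\frac12}+\eps^{\frac12}\|Y\|_1+|b_0|+|b_1|+|b_2|\la1,\label{eq:high1}\\
\|Z\|_0\la\sigma^{\frac12},\qquad\|f_1Z-b_1\|_{-1}\la\sigma^{\frac14},\label{eq:high2}\\
\|Y\|_0+\|f_2Y-b_2\|_{-\frac12}+\|f_1Y-(b_1+b_2)X\|_{-1}\la\sigma^{\frac1{16}},\label{eq:high3}\\
\|S_\sigma^\perp(f_1y)-\lL(Z\zeta)+Z\partial_t\zeta\|_{-1,q}\la\|y-\zeta\|_{0,q}+\sigma\|y\|_{1,q}+\sigma^{\frac12}\|\zeta\|_{2,q}.\label{eq:high4}
\end{gather}
\end{thm}

\subsection{The equation for the remainder}

Let $\fc=C^{(2)}-m_\eps$, so that $|\fc|\la1$. For an edge field $g$, let
\begin{equation*}
Q(g)=\eps^{-\frac32}\big[W'(\eps^{\frac32}(\nabla X+g))-W'(\eps^{\frac32}\nabla X)\big]-ag .
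\end{equation*}
Since $W'''$ is bounded, we have
\begin{equation}\label{eq:Q}
Q(0)=0,\qquad|Q(g)-Q(g')|\lesssim\eps^{\frac32}(|g|+|g'|)\,|g-g'| .
\end{equation}
The function $X+u$ solves \eqref{eq:main} with an additional force $\eta$ if and only if $\rR(u)=\eta$, where
\begin{equation}\label{eq:R}
\rR(u)=\lL u-\dv Q(\nabla u)+F(X+u)+\fc\,(X+u).
\end{equation}
For each realisation of $X$, this is a finite system of ordinary differential equations.

For two functions $u,u'$, the difference $\rR(u')-\rR(u)$ has the form $(\partial_t-\dv\tilde a\nabla+\tilde c)(u'-u)$, with $\tilde a\in[a_-,a_+]$ and $\tilde c$ locally bounded. This gives the \emph{comparison principle}: if $\rR(u)\le\rR(u')$ on $[s,t]$ and $u(s)\le u'(s)$, then $u\le u'$ on $[s,t]$.

\section{Solution theory}\label{sec:solution}

\subsection{The comparison theorem}

The arguments of this section are pathwise, except for the final corollary. They use Theorem~\ref{th:objects} and Appendix~\ref{app:heat}.

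\begin{thm}\label{th:comparison}
Suppose $\lambda>0$. Let $\kappa>0$ be sufficiently small and let $\delta=\eps^{\kappa/20}$. With high probability, the following holds for all $\tau\le T_\eps$ and all $u_0$ with $\|u_0\|_3\le\eps^{-\kappa}$. If
\begin{equation*}
\rR(u)=0\ \text{ and }\ \bar\rR(\bar u)=2\delta\ \text{ on }[0,\tau],\qquad u(0)+\delta\le u_0\le\bar u(0)-\delta,
\end{equation*}
then $u\le\bar u+\delta$ on $[0,\tau]$.
\end{thm}

Applying the theorem to $-\xi$ gives the corresponding lower bound, with the force $-2\delta$.

For $\mu\in[\eps,1]$ we use the norms
\begin{equation*}
\tn y_\mu=\|y\|_0+\mu\|\nabla y\|_0,\qquad[f]_\mu=\inf\big\{\|g\|_0+\mu\|g_0\|_0:\ f=\dv g+g_0\big\}.
\end{equation*}
Lemma~\ref{le:calculus}(1) with \eqref{eq:leibniz}, and Corollary~\ref{co:schauder}, give
\begin{equation}\label{eq:mu}
[fy]_\mu\la\|f\|_{-1}\tn y_\mu,\qquad\tn h_\mu\la\mu\,[(\lL+\mu^{-2})h]_\mu ,
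\end{equation}
uniformly in $\mu$. The second bound holds if $h$ is periodic or vanishes at the initial time.

\subsection{Some preliminary bounds}

We begin with a crude form of coming down from infinity.

\begin{lem}\label{le:down}
Suppose $V^{(4)}\ge c_0>0$ and let $\kappa>0$. With high probability, every $u$ with $|\rR(u)|\le1$ on an interval $[s,t]$ satisfies
\begin{equation*}
\|u(t)\|_0\le3\max\big(\|u(s)\|_0,\eps^{-\kappa}\big).
\end{equation*}
If $t-s\ge1$, it also satisfies $\|u(t)\|_0\le3\eps^{-\kappa}$.
\end{lem}

\begin{proof}
Let $K\ge\eps^{-\kappa}$ and $s'=s+3000/(c_0K^2)$. We construct $U$ on $[s,s']$ with
\begin{equation}\label{eq:barrier}
\rR(U)\ge1,\qquad K/5\le U\le3K,\qquad U(s)\ge K,\qquad U(s')\le K/2 .
\end{equation}
By comparison, $u(s)\le K$ then implies $u\le3K$ on $[s,s']$ and $u(s')\le K/2$. Repeating this with fixed $K$ gives the first upper bound. Running first through $K=2^j\eps^{-\kappa}$ with decreasing $j$ takes a total time $O(\eps^{2\kappa})$, and gives the second. The lower bounds follow by symmetry.

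Let $\ell$ be the affine function of time with $\ell(s)=2K$ and $\ell(s')=K/4$. If $U\ge K/5$, Taylor's formula and $F'''\ge c_0$ give
\begin{equation}\label{eq:cubic}
\ell'+F(X+U)\ge f_0+f_1U+\tfrac12f_2U^2+\frac{c_0}{1500}K^3 .
\end{equation}
By \eqref{eq:sizes}, we have $\|X\|_0\la\eps^{-1/2}$ and $\|f_j\|_0\la\eps^{(j-3)/2}$. So if $K\ge\eps^{-3/5}$, the function $U=\ell$ satisfies \eqref{eq:barrier}.

If $K<\eps^{-3/5}$, let $\mu=1/K$ and $Y=Y_1$. We take $U=y-Y$ and $y=\ell+h$, where $h(s)=0$ and
\begin{equation}\label{eq:hbarrier}
(\lL+K^2)h=\dv Q(\nabla U)+f_1Y-\tfrac12f_2Y^2-\fc X-(f_1-f_2Y)y-\tfrac12(S_\mu^\perp f_2)y^2 .
\end{equation}
By Theorem~\ref{th:objects} and Lemma~\ref{le:calculus}, the fields $X$, $f_1$, $f_1Y$, $f_2Y$ and $f_2Y^2$ are $\la1$ in $\|\cdot\|_{-1}$. Moreover $\|S_\mu^\perp f_2\|_{-1}\la K^{-1/2}$ and $\|S_\mu f_2\|_0\la K^{1/2}$.

As long as $\tn h_\mu\le K^{3/4}$, we have $\tn y_\mu\lesssim K$ and
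\begin{equation*}
\|Q(\nabla U)\|_0\la\eps^{\frac12}+\eps^{\frac32}K^{\frac72}\lesssim K^{\frac32}.
\end{equation*}
The right hand side of \eqref{eq:hbarrier} is then $\la K^{3/2}$ in $[\cdot]_\mu$, and \eqref{eq:mu} improves the bound to $\tn h_\mu\la K^{1/2}$. By continuity in time, with high probability $h$ exists on $[s,s']$ and $\tn h_\mu\le K^{3/4}$. This gives the last three properties in \eqref{eq:barrier}. Finally, by \eqref{eq:cubic} and \eqref{eq:hbarrier},
\begin{equation*}
\rR(U)\ge\frac{c_0}{1500}K^3+\ell-K^2h+S_1f_0+\tfrac12(S_\mu f_2)y^2+\fc\,U\ge1 ,
\end{equation*}
since every term after the first is $\la K^{11/4}$.
\end{proof}

For the rest of this section we fix $\sigma=\eps^{c/10}$, with $c$ from Theorem~\ref{th:objects}. We compare both \eqref{eq:main} and the standard model with the regularised equation
\begin{equation}\label{eq:psi}
\bar\lL\psi+S_\sigma B(\psi)=\eta,\qquad B(\psi)=\bar f_0+\bar f_1\psi+\tfrac12\bar f_2\psi^2+\lambda\psi^3+(\bar b_0-m_\eps)(\bar X+\psi),
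\end{equation}
in which $\eta\in[-1,1]$ is a constant.

\begin{prop}\label{pr:approx}
There is $\kappa_0>0$ such that the following holds with high probability. Let $K=\eps^{-\kappa_0}$, and let $\psi$ solve \eqref{eq:psi} on $[0,\tau]$ with
\begin{equation}\label{eq:hyp}
\|\psi\|_{\frac12}+\sigma^{\frac12}\|\psi\|_1+\|\bar f_1\psi\|_{-1}+\sigma^5\|\psi(0)\|_3\le K .
\end{equation}
Then there is a function $U$ on $[0,\tau]$ such that
\begin{equation*}
\|U-\psi\|_0\le\sigma^{\frac1{40}},\qquad\|\rR(U)-\eta\|_0\le\sigma^{\frac1{40}} .
\end{equation*}
\end{prop}

\begin{proof}
Below, $C$ denotes exponents that depend only on the growth of $V^{(5)}$.

\emph{Step 1: the ansatz.} By \eqref{eq:hyp} and Lemma~\ref{le:calculus}, $\|B(\psi)\|_{-3/2}\la K^3$. Duhamel's formula and \eqref{eq:psi} give
\begin{equation}\label{eq:psireg}
\|\psi\|_3+\|\nabla\partial_t\psi\|_0\la K^3\sigma^{-5}.
\end{equation}
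For $\zeta=S_{\sigma^{1/4}}\psi$ we get in the same way
\begin{equation}\label{eq:zetareg}
\|\psi-\zeta\|_0\lesssim K\sigma^{\frac18},\qquad\|\zeta\|_1\lesssim K\sigma^{-\frac18},\qquad\|\zeta\|_2+\|\partial_t\zeta\|_0\la K^3\sigma^{-\frac38}.
\end{equation}
Define
\begin{equation*}
U_0=\psi^\chi-Y-\widetilde Y-Z\zeta .
\end{equation*}
By interpolation, $\|\chi\|_{1/2}\la\eps^{1/2}$ and $\|Z\|_{1/2}\la\sigma^{1/4}$. Since $\eps^{1/2}\le\eps^c=\sigma^{10}$, we obtain
\begin{equation}\label{eq:U0}
\begin{gathered}
\|U_0-(\psi-Y)\|_{\frac12}\la K^3\sigma^{\frac14},\qquad\|U_0-\psi\|_0\la K^3\sigma^{\frac1{16}},\\
\|U_0\|_{\frac12}+\eps^{\frac12}\|U_0\|_1\la K^3 .
\end{gathered}
\end{equation}

\emph{Step 2: the error is small in $\|\cdot\|_{-1}$.} Write $A\simeq A'$ if $\|A-A'\|_{-1}\la K^C\sigma^{1/16}$. We claim that $\rR(U_0)\simeq\eta$. By \eqref{eq:Q}, \eqref{eq:U0} and $F^{(4)}=\sqrt\eps\,V^{(5)}(\sqrt\eps\,\cdot)$,
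\begin{equation*}
\rR(U_0)\simeq\big(\lL U_0+f_0+f_1\psi\big)+f_1(U_0-\psi)+\tfrac12f_2U_0^2+\tfrac16f_3U_0^3+\fc\,(X+\psi).
\end{equation*}
We treat the terms in this order.

By \eqref{eq:low3} and \eqref{eq:psireg}, $\lL\psi^\chi\simeq\bar\lL\psi$. By \eqref{eq:high4} with $y=\psi$, together with \eqref{eq:high2} and \eqref{eq:zetareg}, $\lL(Z\zeta)\simeq S_\sigma^\perp(f_1\psi)$. Also $\lL(Y+\widetilde Y)=f_0-S_\sigma\bar f_0$. Using \eqref{eq:low2} in the last step, we find
\begin{equation*}
\lL U_0+f_0+f_1\psi\simeq\bar\lL\psi+S_\sigma(\bar f_0+f_1\psi)\simeq\bar\lL\psi+S_\sigma(\bar f_0+\bar f_1\psi).
\end{equation*}
Next, by \eqref{eq:low1}, \eqref{eq:low4}, \eqref{eq:high2}, \eqref{eq:high3} and the product bound \eqref{eq:prod1},
\begin{equation*}
f_1(U_0-\psi)=f_1\chi_i\nabla_i\psi-f_1\widetilde Y-f_1Y-f_1Z\zeta\simeq-(b_1+b_2)X-b_1\psi .
\end{equation*}
By \eqref{eq:U0}, \eqref{eq:high3} and \eqref{eq:prod1} with $\alpha=\frac12$,
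\begin{equation*}
\tfrac12f_2U_0^2\simeq\tfrac12f_2\psi^2-f_2Y(\psi-\tfrac12Y)\simeq\tfrac12f_2\psi^2-b_2\psi,\qquad f_3U_0^3\simeq f_3\psi^3 .
\end{equation*}
We add these up and use $\fc-b_1-b_2=b_0-m_\eps$. This gives
\begin{equation*}
\rR(U_0)\simeq\bar\lL\psi+S_\sigma(\bar f_0+\bar f_1\psi)+\Big[\tfrac12f_2\psi^2+\tfrac16f_3\psi^3+(b_0-m_\eps)(X+\psi)\Big].
\end{equation*}
By \eqref{eq:low1} and \eqref{eq:low4}, we may put bars on $f_2$, $f_3$, $b_0$ and $X$. The resulting bracket is $\la K^3$ in $\|\cdot\|_{-1/2}$, so applying $S_\sigma$ changes it by $\la K^3\sigma^{1/2}$ in $\|\cdot\|_{-1}$. Hence $\rR(U_0)\simeq\bar\lL\psi+S_\sigma B(\psi)=\eta$.

\emph{Step 3: making the error pointwise small.} Let $\mu=\sigma^{1/48}$, and let $h$ solve
\begin{equation*}
\rR(U_0+h)=\eta-\mu^{-2}h,\qquad h(0)=0 .
\end{equation*}
Written out, this is
\begin{align*}
(\lL+\mu^{-2})h={}&\eta-\rR(U_0)+\dv\big[Q(\nabla U_0+\nabla h)-Q(\nabla U_0)\big]\\
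&-\big[F(X+U_0+h)-F(X+U_0)\big]-\fc\,h .
\end{align*}
Suppose $\tn h_\mu\le\mu$. By \eqref{eq:Q}, the first bracket is $\la K^3\eps\|\nabla h\|_0\le K^3\tn h_\mu$. By Taylor's formula, the second bracket is $(f_1+f_2U_0+\frac12f_2h+z)h$ with $\|z\|_0\la K^C$. The factor in front of $h$ is $\la K^C$ in $\|\cdot\|_{-1}$. So \eqref{eq:mu} gives
\begin{equation*}
\tn h_\mu\le\Lambda K^C\mu\big(\sigma^{\frac1{16}}+\tn h_\mu\big),\qquad\Lambda\la1 .
\end{equation*}
For $\kappa_0$ small, $\Lambda K^C\le\sigma^{-1/100}$ with high probability, and then $\tn h_\mu\le2\mu\,\sigma^{\frac1{16}-\frac1{100}}$. This improves the assumed bound, so it holds on all of $[0,\tau]$ by continuity. Since $\frac1{16}-\frac1{100}-\frac1{48}>\frac1{40}$, the function $U=U_0+h$ has the required properties.
\end{proof}

\subsection{Proof of Theorem~\ref{th:comparison}}

We take $\kappa\le\min(\kappa_0/5,\,c/100)$, so that $\sigma^{1/40}\le\delta/4$. Let $\rho=\eps^\kappa$ and
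\begin{equation*}
\Psi=\bar Y_\rho-\bar Y_\sigma=\bar\gG(S_\sigma-S_\rho)\bar f_0 .
\end{equation*}
We apply Theorem~\ref{th:objects} to the standard model at the scales $\rho$ and $\sigma$. Together with Corollary~\ref{co:schauder} and the smoothing property of $S_\sigma$ and $S_\rho$, it gives
\begin{equation}\label{eq:Psi}
\|\Psi\|_0\la\rho^{\frac1{16}},\qquad\|\Psi\|_{\frac12}+\|\bar f_1\Psi\|_{-1}+\sigma^{\frac12}\|\Psi\|_1+\sigma^5\|\Psi\|_3\la1 .
\end{equation}
In particular, $\|\Psi\|_0\le\delta/2$ with high probability. Let $\psi$ solve \eqref{eq:psi} with $\eta=\delta$ and $\psi(0)=u_0-\Psi(0)$. Let $v=\psi+\Psi$, so that $v(0)=u_0$.

\emph{Step 1: a priori bound.} Let $\tau_*\le T_\eps$ be the largest time such that $\psi$ exists and $\|v\|_1\le\eps^{-4\kappa}$ on $[0,\tau_*]$. By \eqref{eq:Psi}, the bound \eqref{eq:hyp} holds on this interval. Let $U$ and $\bar U$ be the functions given by Proposition~\ref{pr:approx} for \eqref{eq:main} and for the standard model. The latter satisfies $|\bar\rR(\bar U)|\le1$ and $\|\bar U(0)\|_0\le2\eps^{-\kappa}$. Since $\lambda>0$, Lemma~\ref{le:down} applies to the standard model. It gives $\|\bar U\|_0\le6\eps^{-\kappa}$, and hence $\|v\|_0\le7\eps^{-\kappa}$.

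Now let $\mu=\eps^{2\kappa}$ and $h=v-u_0$. Then $h(0)=0$ and
\begin{equation*}
(\bar\lL+\mu^{-2})h=\mu^{-2}h-\bar\lL u_0+\delta-S_\rho\bar f_0-S_\sigma\big(B(\psi)-\bar f_0\big).
\end{equation*}
In $B(\psi)$ we write
\begin{equation*}
\bar f_1\psi+\tfrac12\bar f_2\psi^2=(\bar f_1-\bar f_2\Psi)v+\tfrac12\bar f_2v^2-\bar f_1\Psi+\tfrac12\bar f_2\Psi^2 .
\end{equation*}
The coefficients of this polynomial in $v$ are $\la1$ in $\|\cdot\|_{-1}$, and $S_\sigma$ does not increase $[\cdot]_\mu$. Therefore \eqref{eq:mu} gives
\begin{equation*}
\|\nabla h\|_0\la\mu^{-1}\eps^{-\kappa}+\eps^{-3\kappa}+\eps^{-\kappa}\mu\|\nabla v\|_0\lesssim\eps^{-3\kappa}.
\end{equation*}
So $\|v\|_1\le\frac12\eps^{-4\kappa}$ with high probability, and $\tau_*=T_\eps$ by continuity.

\emph{Step 2: comparison.} On $[0,T_\eps]$ we have $\rR(U)\ge0$ and $\bar\rR(\bar U)\le2\delta$. Both $U(0)$ and $\bar U(0)$ are within $\delta$ of $u_0$. The comparison principle gives $u\le U$ and $\bar U\le\bar u$. Since $\|U-\bar U\|_0\le\delta$, the theorem follows.\qed

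\begin{cor}\label{co:coupling}
In the setting of Theorem~\ref{th:dynamics}, or for a sample $\Phi_\eps$ of $\pi_\eps$ in the setting of Theorem~\ref{th:measure}, one can couple $\Phi_\eps$ with fields $\bar\Phi^-_\eps\le\bar\Phi_\eps^+$ and $\Xi_\eps$ so that \eqref{eq:sandwich} holds with high probability. In the topology of the theorem, $\Xi_\eps\to0$ in probability, and both $\bar\Phi_\eps^\pm$ converge in law to the claimed limit.
\end{cor}

\begin{proof}
Let $\Xi_\eps=X-\bar X$. Interpolating between \eqref{eq:sizes} and \eqref{eq:low1} gives $\|\Xi_\eps\|_{-\alpha_0}\la\eps^{c'}$ with $c'>0$. By \eqref{eq:duality}, the same bound holds for the $\cC^{-\alpha_0}$ norm of the extension, uniformly in time.

\emph{Dynamics.} Start \eqref{eq:X} at time $-T_\eps$ from a sample of its invariant measure $\gamma_\eps$, independent of $\xi$. Let $X_*$ be the value at time $0$. It has law $\gamma_\eps$ and is independent of the noise on $[0,T_\eps]$. Since $\gamma_\eps$ is even and uniformly log-concave, each coordinate has variance at most $\eps^{-3}$. By contraction, $\|X_*-X(0)\|_0\le\delta$ with high probability. Define $\bar X_*$ in the same way.

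Take $\Phi_\eps(0)=X_*+u_0$. Let $\bar\Phi_\eps^\pm$ solve the standard model with the additional force $\pm2\delta$, starting from $\bar X_*+u_0\pm4\delta$. They are ordered by the comparison principle. Theorem~\ref{th:comparison} and its mirror image, with $u_0\pm2\delta$ in place of $u_0$, give \eqref{eq:sandwich} as long as $\Phi_\eps$ exists. This also excludes explosion by time $T$. The shifts of the initial condition and of the noise have Cameron--Martin norm $O(\delta)$. So the laws of $\bar\Phi_\eps^\pm$ are within $O(\delta)$ in total variation of the law in Theorem~\ref{th:standard}(1).

\emph{Gibbs measures.} Start \eqref{eq:main} at time $-1$ from an independent sample of its invariant measure $\pi_\eps$. By Lemma~\ref{le:down}, $\|\Phi_\eps(0)-X(0)\|_0\le3\eps^{-\kappa/2}$ with high probability. Let $\bar\Phi_\eps^\pm$ solve the standard model with force $\pm2\delta$. As initial values we take independent uniform variables on $\pm[\eps^{-1},\eps^{-1}+1]$. Since $\|\bar X\|_0\la\eps^{-1/2}$, Theorem~\ref{th:comparison} with $u_0=\pm\eps^{-\kappa}$ gives \eqref{eq:sandwich} at time $T_\eps$, and $\Phi_\eps(T_\eps)$ has law $\pi_\eps$.

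Removing the force changes the law of $\bar\Phi_\eps^\pm(T_\eps)$ by $O(\delta\sqrt{T_\eps})$ in total variation. From the explicit density of $\bar\pi_\eps$, the initial laws have relative entropy at most $\eps^{-C}$ with respect to $\bar\pi_\eps$. By Theorem~\ref{th:standard}(3), the unforced dynamics reduces it to at most $\eps^{-C}e^{-c_*T_\eps}$, which tends to zero. Pinsker's inequality and Theorem~\ref{th:standard}(2) finish the proof.
\end{proof}

\section{Convergence of the stochastic objects}\label{sec:objects}

We now prove Theorem~\ref{th:objects}. The exponent $c>0$ may decrease from line to line.

\subsection{A concentration criterion}

Let $D_k$ be the derivative with respect to $\xi$ in the direction $k$. Throughout this section,
\begin{equation*}
\|k\|_{L^2}\le1,\qquad w=\gG k,\qquad\bar w=\bar\gG k,
\end{equation*}
and all bounds are uniform in $k$. Differentiating the defining equations gives
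\begin{equation}\label{eq:D}
\begin{gathered}
D_kX=w,\qquad D_kf_j=f_{j+1}w,\qquad|D_ka|\lesssim\eps^{\frac32}|\nabla w|,\\
D_k(\gG f)=\gG\big[D_kf+\dv(D_ka\,\nabla\gG f)\big].
\end{gathered}
\end{equation}

\begin{lem}\label{le:poincare}
Let $(G_z)$ be Malliavin differentiable real random variables. Suppose that $z$ consists of a fixed number of lattice points and of real parameters in $[-\eps^{-1},\eps^{-1}]$. Suppose also that $G_z$ is $\frac14$-H\"older in the real parameters, with norm $\la\eps^{-C}$ for some $C$. If $\sup_z|D_kG_z|\la1$, then $\sup_z|G_z-\E G_z|\la1$.
\end{lem}

\begin{proof}
The Gaussian Poincar\'e inequality in $L^p$ \cite{Pis86} states that
\begin{equation*}
\E|G-\E G|^p\le C_p\,\E\sup_{\|k\|_{L^2}\le1}|D_kG|^p .
\end{equation*}
By H\"older continuity, it is enough to take the supremum over $\eps^{-C'}$ values of $z$, where $C'$ does not depend on $p$. Sum the inequality over these values and take $p$ large.
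\end{proof}

The regularity hypotheses hold for all our fields. Indeed, if $O$ is the periodic solution of $\partial_tO=-O+\xi$, the maximum principle gives $\|X-O\|_0\lesssim\eps^{-2}\|O\|_0$. By \eqref{eq:X}, the H\"older norm of $X$ in time is then $\la\eps^{-C}$. The other fields are obtained from $X$ by finite differences, by $C^1$ functions of polynomial growth, and by solving linear equations that obey the maximum principle.

Each norm $\|\cdot\|_\alpha$ is comparable to a supremum of linear functionals indexed as in the lemma. So, for a deterministic $A\ge\eps^2$,
\begin{equation}\label{eq:criterion}
\|D_kf\|_\alpha\la A\qquad\Longrightarrow\qquad\|f-\E f\|_\alpha\la A .
\end{equation}
We use this repeatedly without further mention.

The means are determined by symmetry. All the fields are stationary, and taking expectations in $\lL\gG f=f$ shows that $\E\gG f=\E f$. Since $\E f_1=0$, the fields $Z$ and $\chi$ are centred. The fields $X$, $f_0$, $f_2$, $Y$, $\widetilde Y$ and $f_1Y$ are odd in $\xi$, so they are centred too. The lattice reflections and permutations give
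\begin{equation*}
\E[f_1\chi_i]=0,\qquad\E[a\nabla Z]=0,\qquad\E J_i=a_\eps\e_i
\end{equation*}
for some number $a_\eps$. We also set $\lambda_\eps=\frac16\E f_3$.

\subsection{The free field and the corrector}

By Corollary~\ref{co:schauder}, $\|w\|_{1,2}\la1$. With Sobolev's and H\"older's inequalities, this gives
\begin{equation}\label{eq:w}
\|w\|_{1,2}+\|w\|_{\frac12,3}+\|w\|_{0,6}\la1,\qquad\|D_ka\|_{0,q}\la\eps^{\frac3q}\quad(q\ge2).
\end{equation}
By \eqref{eq:prod2}, multiplication by $w$ therefore costs half a derivative. It follows that $\|X\|_{-1/2}\la1$. Hence $\|\sqrt\eps X\|_0\la1$, so that $\|f_3\|_0\la1$ and $\|f_4\|_0\la\eps^{1/2}$. We now use $D_kf_j=f_{j+1}w$ and \eqref{eq:prod2} for $j=3,2,1,0$ in turn, and obtain
\begin{equation}\label{eq:fj}
\|f_3-6\lambda_\eps\|_{-\frac12}\la\eps^{\frac12},\qquad\|f_2\|_{-\frac12}+\|f_1\|_{-1}+\|f_0\|_{-\frac32}\la1 .
\end{equation}

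Corollary~\ref{co:schauder} gives $\|\chi\|_1\la1$. Since $D_k\chi_i=\gG\dv(D_ka\,(\e_i+\nabla\chi_i))$, it also gives
\begin{equation*}
\|D_k\chi\|_{1,2}+\|D_kJ\|_{0,2}\la\eps^{\frac32}.
\end{equation*}
On the lattice, $\|\cdot\|_0\lesssim\eps^{-1/2}\|\cdot\|_{1,2}$ and $\|\cdot\|_{-1}\lesssim\eps^{-1/2}\|\cdot\|_{0,2}$. This proves the first of the bounds
\begin{equation}\label{eq:corrector}
\|\chi\|_0+\|J_i-a_\eps\e_i\|_{-1}\la\eps,\qquad\|f_1\chi\|_{-\frac12}\la\eps^{\frac12}.
\end{equation}
For the second, apply \eqref{eq:prod2} with $\alpha=0$ to $D_k(f_1\chi)=f_2\chi w+f_1D_k\chi$, using $\|f_2\chi\|_0\la\eps^{1/2}$ and $\|f_1\|_0\la\eps^{-1}$. Part (i) of the theorem is proved.

\begin{prop}\label{pr:constants}
The law of $\sqrt\eps X(0,0)$ converges, with all its moments, to a measure $\nu$. The same is true of the law of $\sqrt\eps\,\Phi(0)$ under $\gamma_\eps$. There is $\bar a\in[a_-,a_+]$ such that
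\begin{equation*}
|a_\eps-\bar a|+|\lambda_\eps-\lambda|\lesssim\eps^c .
\end{equation*}
\end{prop}

\begin{proof}
We use the microscopic fields
\begin{equation*}
\phi(s,x)=\sqrt\eps X(\eps^2s,\eps x),\qquad\omega(s,x)=\eps^{-1}\chi_1(\eps^2s,\eps x),
\end{equation*}
extended periodically to $\Z^3$. In this proof $\nabla$, $\dv$ and $S_r$ refer to $\Z^3$. Let $N\le N'\le3N$, and mark the objects for $N'$ with a prime. The four fields $\phi,\phi',\omega,\omega'$ are $\la1$ uniformly. Couple the two systems so that their microscopic noises agree on $[-2N,0]\times\{|x|\le N/3\}$.

We need one consequence of Theorem~\ref{th:nash}. Let $|y|\la1$, and suppose that $|(\partial_s-\dv\tilde a\nabla)y|\la\theta$ on $[s-\ell^2,s]\times\{|x|\le N/4\}$, where $\tilde a\in[a_-,a_+]$ and $1\le\ell\le\sqrt N$. Multiply $y$ by the indicator of this ball and apply Duhamel's formula. The boundary terms are exponentially small, so for $|x|\le N/6$,
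\begin{equation}\label{eq:local}
\big|y(s,x)-\tilde P_{s,s-\ell^2}\,y(s-\ell^2)(x)\big|\la\ell^2\theta+N^{-1},
\end{equation}
where $\tilde P$ is the heat kernel of $\tilde a$.

First take $y=\phi-\phi'$, with $\theta=N^{-2}$ and $\ell=\sqrt N$. Let $r=N^{1/4}$. The bound on $\|X\|_{-1/2}$ says that $|S_ry|\la r^{-1/2}$. By Theorem~\ref{th:nash}, the operator $\tilde P_{s,s-\ell^2}S_r^\perp$ has norm $\lesssim(r/\ell)^\beta$ on bounded functions. Hence $|\phi-\phi'|\la N^{-\beta/8}$ on $[-N,0]\times\{|x|\le N/6\}$, and the same holds for $a-a'$ there.

Next, recall that $\partial_s\omega=\dv(a(\e_1+\nabla\omega))-N^{-2}\omega$. So \eqref{eq:local}, with both radii halved, applies to $y=\omega-\omega'$ with $\tilde a=a$, $\theta=N^{-\beta/8}$ and $\ell=N^{\beta/32}$. The H\"older continuity of the kernel then gives
\begin{equation*}
|\nabla(\omega-\omega')(0,0)|\la\ell^{-\beta}+N^{-\beta/16}.
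\end{equation*}
Thus $\phi-\phi'$ and $J_1-J_1'$ are $\la N^{-c}$ at the origin. Summing along $N,3N,9N,\dots$ proves convergence with a polynomial rate. The statement for $\gamma_\eps$ follows because \eqref{eq:X} is a contraction which preserves $\gamma_\eps$.

Finally, testing the corrector equation with $\chi_1$ gives $\E[\nabla\chi_1\cdot J_1]=-\E\chi_1^2$. Therefore
\begin{equation*}
a_\eps=\E[(\e_1+\nabla\chi_1)\cdot J_1]+\E\chi_1^2=\E a-\E[\nabla\chi_1\cdot a\nabla\chi_1]-\E\chi_1^2 .
\end{equation*}
The first expression is at least $a_-$ by Jensen's inequality, and the second is at most $a_+$.
\end{proof}

\subsection{Low frequencies}

\emph{The two-scale expansion.} Write $\psi_i=\nabla_i\psi$, viewed as a function on sites. By \eqref{eq:leibniz},
\begin{equation*}
a\nabla\psi^\chi=J_i\psi_i^\circ+a\chi_i^\circ\nabla\psi_i+a(\nabla\psi-\e_i\psi_i^\circ).
\end{equation*}
We also have $\dv J_i=\partial_t\chi_i+\chi_i$ and $\dv(\e_i\psi_i^\circ)=\e_i\cdot\nabla\psi_i$. Hence
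\begin{align*}
\lL\psi^\chi-\bar\lL\psi-\chi_i\partial_t\psi_i={}&-(J_i-\bar a\e_i)\cdot\nabla\psi_i\\
&-\dv\big[a\chi_i^\circ\nabla\psi_i+(a-\bar a)(\nabla\psi-\e_i\psi_i^\circ)\big].
\end{align*}
Since $\|\nabla\psi-\e_i\psi_i^\circ\|_{0,q}\lesssim\eps\|\psi\|_{2,q}$, the bound \eqref{eq:low3} follows from \eqref{eq:corrector}, Proposition~\ref{pr:constants} and \eqref{eq:prod1}.

We apply it to $\psi=S_\rho\bar w$, for which $\|\psi\|_{3,2}+\|\nabla\partial_t\psi\|_{L^2}\la\rho^{-2}$. We have $k-\bar\lL\psi=S_\rho^\perp k=\dv g$ with $\|g\|_{L^2}\lesssim\rho$. The energy estimate \eqref{eq:energy} gives
\begin{equation}\label{eq:wtwo}
\|w-\psi^\chi\|_{\mathrm{en}}+\|\bar w-\psi\|_{\mathrm{en}}\la\rho+\eps^c\rho^{-2}.
\end{equation}
Taking for $\rho$ a small power of $\eps$, we get $\|w-\bar w\|_{0,2}\la\eps^c$. By interpolation with \eqref{eq:w}, also $\|w-\bar w\|_{1/2,2}\la\eps^c$.

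\medskip\noindent
\emph{Proof of \eqref{eq:low1} and \eqref{eq:low2}.} The bounds on $f_3-\bar f_3=f_3-6\lambda$ and $f_1\chi$ follow from \eqref{eq:fj}, \eqref{eq:corrector} and Proposition~\ref{pr:constants}. Since $\|\cdot\|_{-3}\lesssim\|\cdot\|_{-1,2}$, we have $\|X-\bar X\|_{-3}\la\eps^c$. For $j=2$ and $j=1$, we use
\begin{equation*}
\|D_k(f_j-\bar f_j)\|_{-1,2}\la\|f_{j+1}-\bar f_{j+1}\|_{-1}\|w\|_{1,2}+\|\bar f_{j+1}\|_{-\frac12}\|w-\bar w\|_{\frac12,2}.
\end{equation*}
For $j=2$ this gives $\|f_2-\bar f_2\|_{-3}\la\eps^c$. Interpolation with the bounds in $\|\cdot\|_{-1/2}$ completes \eqref{eq:low1}.

For $j=1$ we then get $\|f_1-\bar f_1\|_{-3}\la\eps^c$. Write $f_1-\bar f_1=\dv g+g_0$ as in Lemma~\ref{le:calculus}(1). Both $g$ and $g_0$ are $\la1$ in $\|\cdot\|_0$ and $\la\eps^c$ in $\|\cdot\|_{-3}$, so they are $\la\eps^c$ in $\|\cdot\|_{-1}$. Now \eqref{eq:low2} follows from \eqref{eq:prod1} and
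\begin{equation}\label{eq:byparts}
(\dv g+g_0)\,\psi=\dv(g\psi^\circ)-g\cdot\nabla\psi+g_0\psi .
\end{equation}

\noindent
\emph{Proof of \eqref{eq:low4}.} With $\psi=S_\rho\bar w$ again, write
\begin{equation*}
f_1w-\bar f_1\bar w=f_1(w-\psi^\chi)+f_1\chi_i\nabla_i\psi+(f_1-\bar f_1)\psi+\bar f_1(\psi-\bar w).
\end{equation*}
By \eqref{eq:wtwo}, \eqref{eq:low1}, \eqref{eq:low2} and \eqref{eq:prod1},
\begin{equation}\label{eq:f1w}
\Big(\int_{-T_\eps}^{T_\eps}\|(f_1w-\bar f_1\bar w)(t)\|_{-2,2}^2\dd t\Big)^{\frac12}\la\eps^c .
\end{equation}
Corollary~\ref{co:schauder} gives $\|\widetilde Y\|_1\la\sigma^{-1/2}$, and
\begin{equation*}
D_k\widetilde Y=\gG S_\sigma(f_1w-\bar f_1\bar w)+\gG\dv(D_ka\,\nabla\widetilde Y).
\end{equation*}
By the maximum principle and \eqref{eq:f1w}, the first term is $\la\eps^c\sigma^{-7/2}$ in $\|\cdot\|_0$. The second is $\la\eps\sigma^{-1/2}$ in $\|\cdot\|_{1,3}$, and hence in $\|\cdot\|_0$. So $\|\widetilde Y\|_0\la\eps^c\sigma^{-4}$. By \eqref{eq:mu},
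\begin{equation*}
\|\nabla\widetilde Y\|_0\la\mu\sigma^{-\frac32}+\mu^{-1}\|\widetilde Y\|_0 ,
\end{equation*}
and the choice $\mu=\eps^{c/2}$ gives the bound on $\|\widetilde Y\|_1$.

For the constants, let $k_j=S_\sigma\bar f_j$, so that $\|k_j\|_{L^2}\la\sigma^{-3/2}$. Then
\begin{equation*}
b_0-\bar b_0=\E\big[f_1\gG S_\sigma(f_1-\bar f_1)+f_2\widetilde Y+(f_1\gG k_1-\bar f_1\bar\gG k_1)+(f_2\gG k_0-\bar f_2\bar\gG k_0)\big].
\end{equation*}
By stationarity, we may average over space-time inside the expectation. The first two averages are $\la\eps^c\sigma^{-4}$ by \eqref{eq:duality} and Corollary~\ref{co:schauder}. The last two are controlled by \eqref{eq:f1w} and by the bound on $D_k(f_2-\bar f_2)=f_2w-\bar f_2\bar w$. These bounds are pathwise and uniform in $k$, so they apply to the random functions $k_1$ and $k_0$. Part (ii) is proved.

\subsection{High frequencies}

\subsubsection{The process $Z$}

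We have $\|Z\|_1\la\|f_1\|_{-1}\la1$, and hence $|b_1|\la1$. By \eqref{eq:prod1} and \eqref{eq:w},
\begin{equation*}
\|S_\sigma^\perp(f_2w)\|_{-1,3}\lesssim\sigma^{\frac12}\|f_2w\|_{-\frac12,3}\la\sigma^{\frac12},\qquad\|D_ka\,\nabla Z\|_{0,3}\la\eps .
\end{equation*}
So \eqref{eq:D} gives $\|D_kZ\|_{1,3}+\|D_k(a\nabla Z)\|_{0,3}\la\sigma^{1/2}$. By the embeddings in Lemma~\ref{le:calculus}(3),
\begin{equation}\label{eq:Z}
\|Z\|_0+\|a\nabla Z\|_{-1}\la\sigma^{\frac12}.
\end{equation}
Consequently $\|f_2Z\|_{-1/2}\la\|Z\|_{1/2}\la\sigma^{1/4}$. We apply \eqref{eq:prod2} and \eqref{eq:prod3} to the two terms of $D_k(f_1Z)=f_2Zw+f_1D_kZ$. This completes \eqref{eq:high2}.

We turn to \eqref{eq:high4}. By \eqref{eq:leibniz},
\begin{equation*}
\lL(Z\zeta)-Z\partial_t\zeta=\zeta S_\sigma^\perp f_1-a\nabla Z\cdot\nabla\zeta-\dv(aZ^\circ\nabla\zeta).
\end{equation*}
By \eqref{eq:Z}, the last two terms are $\la\sigma^{1/2}\|\zeta\|_{2,q}$ in $\|\cdot\|_{-1,q}$. Write $f_1=\dv g+g_0$ with $\|g\|_0+\|g_0\|_0\la1$. From \eqref{eq:byparts} and $\|S_\sigma^\perp f\|_{-1,q}\lesssim\sigma\|f\|_{0,q}$ we get
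\begin{equation*}
\|S_\sigma^\perp(f_1(y-\zeta))\|_{-1,q}\la\|y-\zeta\|_{0,q}+\sigma\|y-\zeta\|_{1,q}.
\end{equation*}
It remains to bound the commutator
\begin{align*}
S_\sigma^\perp(f_1\zeta)-\zeta S_\sigma^\perp f_1={}&\dv\big(\zeta^\circ S_\sigma g-S_\sigma(g\zeta^\circ)\big)+S_\sigma^\perp(g_0\zeta-g\cdot\nabla\zeta)\\
&+(S_\sigma^\perp g)\cdot\nabla\zeta-\zeta S_\sigma^\perp g_0 .
\end{align*}
Each term is $\la\sigma\|\zeta\|_{2,q}$ in $\|\cdot\|_{-1,q}$. For the first, this holds because the kernel of $S_\sigma$ has first moment $\lesssim\sigma$. For the last two, we use \eqref{eq:prod1}. This proves \eqref{eq:high4}.

\subsubsection{The process $Y$}

We have $\|Y\|_1\la\|f_0\|_{-1}\la\eps^{-1/2}$, and
\begin{equation*}
D_kY=\gG\big[S_\sigma^\perp(f_1w)+\dv(D_ka\,\nabla Y)\big].
\end{equation*}
By \eqref{eq:w}, the field $D_ka\,\nabla Y$ is $\la1$ in $\|\cdot\|_{0,6}$ and $\la\eps$ in $\|\cdot\|_{0,2}$. By \eqref{eq:byparts} and $\|\cdot\|_{-1,6}\lesssim\|\cdot\|_{0,2}$, we have $\|f_1w\|_{-1,6}\la1$. Therefore
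\begin{equation}\label{eq:DY}
\|D_kY\|_{\frac12}\lesssim\|D_kY\|_{1,6}\la1 .
\end{equation}
So $\|Y\|_{1/2}\la1$, and $|b_2|\la1$. For $\sigma=1$, the bound $|b_0|\la1$ follows from \eqref{eq:duality} and Corollary~\ref{co:schauder}. It extends to all $\sigma$ because $b_0+b_1+b_2$ does not depend on $\sigma$. This proves \eqref{eq:high1}. It also shows that $|C^{(2)}|\la1$, so that $\eps C_\eps\to\int V''\dd\nu$.

For \eqref{eq:high3} we need a finer description of $D_kY$. Let $\zeta=S_{\sigma^{1/4}}w$. From \eqref{eq:w} and $\partial_tw=\dv(a\nabla w)-w+k$,
\begin{gather*}
\|w-\zeta\|_{0,2}\la\sigma^{\frac14},\qquad\|w-\zeta\|_{0,3}\la\sigma^{\frac18},\qquad\|\zeta\|_{1,3}\la\sigma^{-\frac18},\\
\|\zeta\|_{2,2}+\|\zeta\|_{1,6}+\|\partial_t\zeta\|_{L^2}\la\sigma^{-\frac14}.
\end{gather*}
We apply \eqref{eq:high4} with $y=w$ and $q=2$, and note that $\|Z\partial_t\zeta\|_{L^2}\la\sigma^{1/4}$. Corollary~\ref{co:schauder} then gives $\|D_kY-Z\zeta\|_{1,2}\la\sigma^{1/4}$. By \eqref{eq:DY} and \eqref{eq:Z}, the same difference is $\la1$ in $\|\cdot\|_{1,6}$. By interpolation,
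\begin{equation}\label{eq:DYZ}
\|D_kY-Z\zeta\|_{1,3}\la\sigma^{\frac18}.
\end{equation}
Since $\|Z\zeta\|_0\la\sigma^{3/8}$, it follows that $\|D_kY\|_0\la\sigma^{1/8}$, and so $\|Y\|_0\la\sigma^{1/8}$.

Next, $D_k(f_2Y)=f_3Yw+f_2D_kY$. By \eqref{eq:prod2} and \eqref{eq:prod3}, these terms are $\la\sigma^{1/8}$ and $\la\sigma^{1/16}$ in $\|\cdot\|_{-1/2}$. Hence $\|f_2Y-b_2\|_{-1/2}\la\sigma^{1/16}$. Finally,
\begin{align*}
D_k\big(f_1Y-(b_1+b_2)X\big)={}&(f_2Y-b_2)w+f_1(D_kY-Z\zeta)\\
&+(f_1Z-b_1)\zeta-b_1(w-\zeta).
\end{align*}
We estimate this in $\|\cdot\|_{-1}$. The first term is $\la\sigma^{1/16}$ by \eqref{eq:prod2}. The second and third are $\la\sigma^{1/8}$ by \eqref{eq:prod3}, \eqref{eq:DYZ} and \eqref{eq:high2}. The last is $\la\|w-\zeta\|_{0,3}\la\sigma^{1/8}$. This proves \eqref{eq:high3}, and completes the proof of Theorem~\ref{th:objects}.\qed

\appendix

\section{Besov norms and heat kernel estimates}\label{app:heat}

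\subsection{Inequalities on the lattice}

Let $s_r$ be the kernel of $S_r$, and let $\bar r=r+\eps$. For bounded $r$ it satisfies the standard bounds
\begin{equation}\label{eq:sr}
\big\|\,|x|^\theta\nabla^ns_r\big\|_{0,q}\lesssim\bar r^{\,\theta-n-3+\frac3q},\qquad\theta\in[0,1].
\end{equation}

\begin{lem}\label{le:calculus}
Let $1\le q\le q'\le\infty$ and $\sigma\in[\eps,1]$.
\begin{enumerate}
\item We have $\|\dv g\|_{-1,q}\lesssim\|g\|_{0,q}$ and $\|\dv g\|_{-2,q}\lesssim\|g\|_{-1,q}$. Conversely, every $f$ can be written as $\dv g+g_0$ with
\begin{equation*}
\|g\|_{0,q}+\|g_0\|_{0,q}\la\|f\|_{-1,q},\qquad\|g\|_{-3}+\|g_0\|_{-3}\lesssim\|f\|_{-3}.
\end{equation*}
\item For $\alpha\le\alpha'$, we have $\|S_\sigma f\|_{\alpha',q}\lesssim\sigma^{\alpha-\alpha'}\|f\|_{\alpha,q}$ and $\|f\|_{\alpha',q}\lesssim\eps^{\alpha-\alpha'}\|f\|_{\alpha,q}$. If also $\alpha\in\{-1,0\}$ and $\alpha'\le\alpha+1$, then $\|S_\sigma^\perp f\|_{\alpha,q}\lesssim\sigma^{\alpha'-\alpha}\|f\|_{\alpha',q}$.
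\item For $\alpha\le0$, we have $\|f\|_{\alpha-3/q+3/q',q'}\lesssim\|f\|_{\alpha,q}$. Moreover
\begin{equation*}
\|y\|_{0,6}\lesssim\|y\|_{1,2},\qquad\|y\|_0\la\|y\|_{1,3},\qquad\|y\|_{\frac12}\lesssim\|y\|_{1,6}.
\end{equation*}
\item For $\alpha\in[0,1]$,
\begin{align}
|\langle f,y\rangle|&\la\|f\|_{-\alpha}\|y\|_{\alpha,1},\label{eq:duality}\\
\|fy\|_{-\alpha,q}&\la\|f\|_{-\alpha}\|y\|_{\alpha,q},\label{eq:prod1}\\
\|fy\|_{-\alpha-\frac12}&\la\|f\|_{-\alpha}\|y\|_{1,2},\label{eq:prod2}\\
\|fy\|_{-\alpha}&\la\|f\|_{-\alpha}\|y\|_0^{1-\alpha}\|y\|_{1,3}^\alpha.\label{eq:prod3}
\end{align}
\end{enumerate}
In this lemma, $\la$ hides only a power of $|\log\eps|$.
\end{lem}

\begin{proof}
For (1), take $g=-\int_0^1\nabla e^{s\Delta}f\dd s$ and $g_0=S_1f$. The bounds in (1) and (2), and the first bound in (3), follow from \eqref{eq:sr} and the semigroup property. The rest of (3) consists of the Sobolev and Morrey inequalities, where the critical exponent costs a logarithm.

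For \eqref{eq:duality}, decompose $f$ into $S_\eps^\perp f$, the pieces $(S_r-S_{2r})f$ for $r=2^j\eps\le\frac12$, and a remainder at unit scale. We have
\begin{equation*}
|\langle(S_r-S_{2r})f,y\rangle|=|\langle S_rf,S^\perp_{\sqrt3r}\,y\rangle|\lesssim\|f\|_{-\alpha}\|y\|_{\alpha,1},
\end{equation*}
and likewise for the two end terms. There are $O(|\log\eps|)$ terms.

For \eqref{eq:prod1}, apply \eqref{eq:duality} to $\langle S_r(fy),h\rangle=\langle f,yS_rh\rangle$. If $q^*$ is the conjugate exponent, then $\|yS_rh\|_{\alpha,1}\lesssim\bar r^{-\alpha}\|y\|_{\alpha,q}\|h\|_{0,q^*}$.

For the last two bounds, write $S_r(fy)(x)=\langle f,h\rangle$ with $h=y\,s_r(x-\cdot)$, and use $\|h\|_{\alpha,1}\lesssim\|h\|_{0,1}^{1-\alpha}\|h\|_{1,1}^\alpha$. By H\"older's inequality, \eqref{eq:sr} and (3),
\begin{equation*}
\|h\|_{0,1}\lesssim\min\big(\bar r^{-\frac12}\|y\|_{1,2},\ \|y\|_0\big),\qquad\|h\|_{1,1}\la\min\big(\bar r^{-\frac32}\|y\|_{1,2},\ \bar r^{-1}\|y\|_{1,3}\big).\qedhere
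\end{equation*}
\end{proof}

\subsection{Bounds for the linearised heat semigroup}

We quote the Nash--Aronson bound and Nash's continuity estimate for time-dependent conductances; see \cite[Appendix~B]{GOS01}.

\begin{thm}\label{th:nash}
Let $P(t,x;s,y)$ be the heat kernel of $\partial_t-\dv\tilde a\nabla$ on $\Z^3$, where $\tilde a(t,\cdot)$ takes values in $[a_-,a_+]$. Let $\tau=1+\sqrt{t-s}$. There are $C$ and $\beta\in(0,1)$, depending only on $a_\pm$, such that
\begin{equation*}
P(t,x;s,y)\le C\tau^{-3}e^{-|x-y|/(C\tau)} .
\end{equation*}
Moving $x$ or $y$ by a distance $r\le\tau$ changes $P$ by at most $(r/\tau)^\beta$ times this bound.
\end{thm}

After rescaling and periodisation, the same bounds hold on $\T_\eps$ for bounded $t-s$, with $\tau=\eps+\sqrt{t-s}$ and with kernels taken relative to $\eps^3\sum_y$. From now on, $P$ is the kernel on $\T_\eps$ for the random coefficients $a$, and $P_{t,s}$ is the associated operator. It is a contraction on every $L^q$.

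\begin{prop}\label{pr:gradient}
Uniformly in $0\le t-s\le1$ and $q\in[1,\infty]$, the operator norms on $L^q$ satisfy
\begin{equation*}
\|\nabla P_{t,s}\|+\|P_{t,s}\dv\|\la\tau^{-1},\qquad\|\nabla P_{t,s}\dv\|\la\tau^{-2}.
\end{equation*}
\end{prop}

\begin{proof}
From Section~\ref{sec:objects} we use only \eqref{eq:D} and Lemma~\ref{le:poincare}. We also use Caccioppoli's inequality on parabolic cylinders $\mathsf Q_r$ of radius $r\in[\eps,1]$:
\begin{equation*}
\|\nabla y\|_{L^2(\mathsf Q_r)}\lesssim r^{-1}\|y\|_{L^2(\mathsf Q_{2r})}+r\|(\partial_t-\dv a\nabla)y\|_{L^2(\mathsf Q_{2r})}.
\end{equation*}

\emph{Step 1: local energy bounds.} Split $w(t)=\int_0^\infty e^{-s}P_{t,t-s}k(t-s)\dd s$ at $s=r^2$. The first part has $L^2$ norm at most $r^2$. The second is pointwise $\lesssim r^{-1/2}$, because $P_{t,t-s}$ maps $L^2$ to $L^\infty$ with norm $\lesssim\min(s,1)^{-3/4}$. So $\|w\|_{L^2(\mathsf Q_{2r})}\lesssim r^2$, and
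\begin{equation}\label{eq:wlocal}
\|\nabla w\|_{L^2(\mathsf Q_r)}\lesssim r .
\end{equation}
For $r\ge4\eps$, cover the slab $[s+r^2,s+4r^2]\times\T_\eps$ by cylinders $\mathsf Q$ of radius $r/4$ with bounded overlap. By Theorem~\ref{th:nash},
\begin{equation}\label{eq:Plocal}
\|\nabla P(\cdot,\cdot\,;s,y)\|_{L^2(\mathsf Q)}\lesssim r^{-\frac32}e^{-\mathrm{dist}(\mathsf Q,y)/(Cr)}.
\end{equation}
On the initial layer $[s,s+16\eps^2]$ this holds with $r=\eps$, since $\nabla$ has norm $\lesssim\eps^{-1}$.

\emph{Step 2: the kernel is close to its mean.} By Duhamel's formula,
\begin{equation*}
D_kP(t,x;s,y)=-\int_s^t\big\langle\nabla P(t,x;t',\cdot),\,D_ka(t')\,\nabla P(t',\cdot\,;s,y)\big\rangle\dd t' .
\end{equation*}
On the first half of $[s,t]$, Theorem~\ref{th:nash} bounds the first gradient by $C\eps^{\beta-1}\tau^{-3-\beta}$. By \eqref{eq:wlocal} and \eqref{eq:Plocal}, the integral of $|\nabla w|\,|\nabla P(\cdot,\cdot\,;s,y)|$ over the slab of scale $r$ is $\lesssim r^{-1/2}$. The sum over dyadic $r\ge\eps$ is $\lesssim\eps^{-1/2}$. The second half of $[s,t]$ is treated symmetrically. Since $|D_ka|\lesssim\eps^{3/2}|\nabla w|$, we get $|D_kP|\lesssim(\eps/\tau)^\beta\tau^{-3}$.

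By stationarity, $\E P(t,x;s,y)=p_{t-s}(x-y)$ for some function $p$. Lemma~\ref{le:poincare} gives $|P-p|\la(\eps/\tau)^\beta\tau^{-3}$. Taking the geometric mean with the upper bound of Theorem~\ref{th:nash}, we find
\begin{equation}\label{eq:TV}
\eps^3\sum_y\Big(1+\frac{|x-y|}\tau\Big)\big|P(t,x;s,y)-p_{t-s}(x-y)\big|\le\Lambda\Big(\frac\eps\tau\Big)^{\beta/2},\qquad\Lambda\la1 .
\end{equation}

\emph{Step 3: the mean is Lipschitz.} By \eqref{eq:Plocal} and the Cauchy--Schwarz inequality, the integral of $(1+|x|/r)|\nabla p_t(x)|$ over $[r^2,4r^2]\times\T_\eps$ is $\lesssim r$. So there is a deterministic time $d(r)\in[r^2,4r^2]$ with
\begin{equation}\label{eq:annealed}
\eps^3\sum_x(1+|x|/r)\,|\nabla p_{d(r)}(x)|\lesssim r^{-1}.
\end{equation}

\emph{Step 4: iteration.} Let $\osc_rh=\max_{|x-x'|\le r}|h(x)-h(x')|$. For $r\ge\eps$ we have $|h(x)-h(y)|\lesssim(1+|x-y|/r)\osc_rh$. Both $P$ and $p$ have mass one. So \eqref{eq:TV} and \eqref{eq:annealed} give, for $\theta\le\frac12$, $4\eps\le r\le\frac12$ and any time $s'$,
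\begin{equation*}
\osc_{\theta r}\big(P_{s'+d(r),s'}h\big)\le C\big(\theta+\Lambda(\eps/r)^{\beta/2}\big)\osc_rh .
\end{equation*}
Given $\kappa\in(0,1)$, fix $\theta$ with $2C\theta\le\theta^{1-\kappa}$. For $r\ge r_*=\eps(\Lambda/\theta)^{2/\beta}$, the prefactor is at most $\theta^{1-\kappa}$.

Let $r_j=\theta^j\sqrt{t-s}/4$, and let $n$ be the first index with $r_n<r_*$. Since $\sum_{j<n}d(r_j)\le t-s$, we can place steps of lengths $d(r_0),\dots,d(r_{n-1})$ consecutively at the end of $[s,t]$. If $n\ge1$, then $r_n\ge\theta r_*\ge\eps$, and
\begin{equation*}
\|\nabla P_{t,s}h\|_0\lesssim\eps^{-1}(r_*/r_0)^{1-\kappa}\|h\|_0\lesssim_\kappa\Lambda^{2/\beta}\eps^{-\kappa}\tau^{-1}\|h\|_0 .
\end{equation*}
If $n=0$, then $\tau\lesssim r_*$ and the last bound is trivial. Since $\kappa$ is arbitrary, this is the claim for $\nabla P_{t,s}$ and $q=\infty$.

\emph{Step 5: the other bounds.} By the semigroup property, $|\nabla_xP|\la\tau^{-4}$. The region $|x-y|>\tau|\log\eps|^2$ is negligible by Theorem~\ref{th:nash}. Summing over $x$ gives the case $q=1$, and interpolation gives all $q$. Steps 3 and 4 apply equally to the adjoint kernel, with time reversed. This gives the bound on $P_{t,s}\dv$. Composing the two bounds at the midpoint of $[s,t]$ gives the last one.
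\end{proof}

\begin{cor}\label{co:schauder}
For $q\in[1,\infty]$ and all periodic $f$,
\begin{equation*}
\|\gG f\|_{1,q}\la\|f\|_{-1,q},\qquad\|\gG f\|_{1,2}\la\|f\|_{L^2}.
\end{equation*}
If $(\lL+\mu^{-2})h=\dv g+g_0$ with $\mu\in[\eps,1]$, and $h$ is periodic or vanishes initially, then
\begin{equation*}
\|h\|_0+\mu\|\nabla h\|_0\la\mu\|g\|_0+\mu^2\|g_0\|_0 .
\end{equation*}
Finally, with $\|y\|_{\mathrm{en}}=\|y\|_{0,2}+\|y\|_{L^2}+\|\nabla y\|_{L^2}$,
\begin{equation}\label{eq:energy}
\|\gG(\dv g+g_0)\|_{\mathrm{en}}\lesssim\|g\|_{L^2}+\|g_0\|_{L^2}.
\end{equation}
\end{cor}

\begin{proof}
The first three bounds follow from Duhamel's formula, Proposition~\ref{pr:gradient}, Lemma~\ref{le:calculus}(1) and $\int_0^1(\eps+\sqrt s)^{-2}\dd s\lesssim|\log\eps|$. For the second, we also use the Cauchy--Schwarz inequality in time. The last bound is obtained by testing the equation with its solution.
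\end{proof}

\section{The standard lattice $\Phi^4_3$ model}\label{app:standard}

For $W(p)=\bar ap^2/2$ and $V(y)=\lambda y^4/4$, equations \eqref{eq:main} and \eqref{eq:C} become
\begin{equation}\label{eq:standard}
\partial_t\bar\Phi_\eps=(\bar a\Delta-1)\bar\Phi_\eps-\lambda\bar\Phi_\eps^3+\big(3\lambda\E\bar X^2-9\lambda^2\E[\bar X^{\diamond2}\,\bar\gG\bar X^{\diamond2}]+m_\eps\big)\bar\Phi_\eps+\xi ,
\end{equation}
where $\bar X^{\diamond2}=\bar X^2-\E\bar X^2$. Up to bounded terms, these are the two usual counterterms. Let $\bar\gamma_\eps$ and $\bar\pi_\eps$ be the corresponding free field and Gibbs measure. The following facts are known.

\begin{thm}\label{th:standard}
Let $\bar a,\lambda>0$. There is a bounded sequence $m_\eps^0$ such that, for every $m\in\R$ and $m_\eps=m_\eps^0+m$, the following hold.
\begin{enumerate}
\item Let $u_0$ be smooth, and let $\bar\Phi_\eps(0)-u_0$ have law $\bar\gamma_\eps$ and be independent of the noise. For every $T$, the solution of \eqref{eq:standard} converges in law in $C([0,T],\cC^{-\alpha_0})$. The limit is the solution of \eqref{eq:phi43} with the initial law described in Theorem~\ref{th:dynamics}.
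\item The measures $\bar\pi_\eps$ converge weakly on $\cC^{-\alpha_0}$ to the $\Phi^4_3$ measure, which is the unique invariant measure of \eqref{eq:phi43}.
\item The measures $\bar\pi_\eps$ satisfy a logarithmic Sobolev inequality uniformly in $\eps$. Consequently, there is $c_*>0$, independent of $\eps$, such that \eqref{eq:standard} decreases the relative entropy with respect to $\bar\pi_\eps$ at least by the factor $e^{-c_*t}$ in time $t$.
\end{enumerate}
\end{thm}

Statement (1) is the lattice approximation theorem of Zhu and Zhu \cite{ZZ18} and Hairer and Matetski \cite{HM18}, combined with global existence \cite{MW17}. It fixes our convention for $m$ in \eqref{eq:phi43}. The way in which lattice functions are interpolated is immaterial, because $\alpha_0>\frac12$ is arbitrary. Statement (2) combines tightness \cite{BFS83,GH21}, invariance of the limit points \cite{HM18} and uniqueness of the invariant measure \cite{HS22}; see also \cite[Section~6]{CGW22}. Statement (3) is the theorem of Bauerschmidt and Dagallier \cite{BD24}, which in finite volume holds for all values of the coupling constant and the mass. Theorem~\ref{th:dynamics} uses only (1).

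\end{document}
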